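# Fluctuations of the Sherrington–Kirkpatrick model with weak magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ising Sherrington–Kirkpatrick model at any fixed inverse temperature $\beta>1$, in a Gaussian magnetic field whose strength $h$ tends to zero with the system size $N$. For $h\ge N^{-1/4+c}$ the free energy satisfies a central limit theorem, with variance asymptotic to an explicit multiple of $Nh^{8/3}$. For weaker fields the variance is $N^{1/3+o(1)}$, so the transition is at $h=N^{-1/4+o(1)}$. We also compute the overlap of two systems with correlated disorder. The free energy results extend to the uniform field in a range of $h$ that contains the transition.

## 1 Introduction

We consider the Sherrington–Kirkpatrick (SK) model with Ising spins in a magnetic field. Its Hamiltonian and free energy are
$$H_N(\sigma)=\frac{\beta}{\sqrt N}\sum_{i<j}g_{ij}\sigma_i\sigma_j+h\sum_i\zeta_i\sigma_i,\qquad F_N=\log\sum_{\sigma\in\{-1,1\}^N}e^{H_N(\sigma)} .$$
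The $g_{ij}$ and $\zeta_i$ are independent standard normal variables. We also treat the uniform field $\zeta_i\equiv1$. Throughout, $\beta>1$ is fixed and $h=h_N\ge0$ tends to zero.

**Model with zero magnetic field.** For $\beta<1$ the fluctuations of $F_N$ are Gaussian and of order one [1]. For $\beta>1$ the spherical model has Tracy–Widom fluctuations of order $N^{1/3}$ [5]. The Ising model has no comparable spectral formula, and was understood much later. Chatterjee [7] bounded the variance by $CN/\log N$. Aronow and Lopatto [2] placed it between the orders $N^{4/15}$ and $N^{7/15}$. The preprints [17, 18] prove that it is of order $N^{1/3}$ and that there is a limiting law.

**Model with magnetic field.** For a fixed nonzero field, Chen, Dey and Panchenko [9] proved a central limit theorem with variance of order $N$. It is natural to ask how weak a field still forces Gaussian fluctuations. For spherical spins Fyodorov and Le Doussal [11] predicted a transition at $h\asymp N^{-1/6}$. Landon and Sosoe [14] proved this, together with limit theorems for overlaps; see also [4, 13]. For Ising spins, Dey and Wu [10] treated vanishing fields at high temperature. Pei [19] described the Parisi measure in a small field, after the limit $N\to\infty$. We know of no earlier limit theorem for the Ising model with $\beta>1$ and a vanishing nonzero field.

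We answer the question of Fyodorov and Le Doussal for the Ising model, throughout the low temperature phase.

1. For $h\ge N^{-1/4+c}$ the fluctuations are Gaussian. The variance is asymptotic to $\frac38Nh^2q_h$, where $q_h\asymp h^{2/3}$ is to leading order the smallest point in the support of the Parisi measure.
2. For $h\le N^{-1/4}$ the variance has the zero field exponent $1/3$.
3. In the Gaussian regime, disorder chaos sets in when the correlation of the couplings is at distance $h^{4/3}$ from one. The overlap then concentrates at the root of an explicit cubic.

We replace the model by a hierarchical one whose centered free energy differs from that of the original by much less than a standard deviation. In this model we prove a cavity equation with error $o(h^2)$ for two replicas with correlated disorder, and a separate bound for weakly correlated disorder. Stein's method then applies, as in [9].

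Several ideas come from earlier work. The Brascamp–Lieb estimate with a pinned spin configuration, and the use of an optimized Guerra interpolation, are due to Aronow and Lopatto [2]. The plan of Sections 4–6 follows the zero field strategy of [17]: short optimized comparisons, projection estimates, a cubic cavity equation whose susceptibility correction is cancelled by additional replicas, exclusion of gaps, and propagation between scales. From [17] we quote only the general calculus stated in Section 3, and we prove the other estimates in the form needed here. The central limit theorem also requires Propositions 5.2 and 5.3 for replicas that do not share all of the disorder. The pinned estimate gives no concentration for such replicas.

### 1.1 Organization of paper

Section 2 states the results and Section 3 collects the tools. Section 4 constructs the regularized models, and Section 5 proves the cavity equations for them. Section 6 verifies the hypothesis under which the construction works. Section 7 proves the main results. Four auxiliary lemmas are proven in the appendix.

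## 2 Main results and notation

### 2.1 Notation

Let $\mu$ be the Parisi measure at zero field and $q_*$ its quantile function. Let $\Psi$ solve
$$\partial_t\Psi+\tfrac{\beta^2}{2}\big(\Psi_{xx}+\mu([0,t])\Psi_x^2\big)=0,\qquad \Psi(1,x)=\log\cosh x .$$
We use the Parisi formula [21] and the uniqueness of $\mu$ [3]. We also use the following facts [15, 19]:
$$\Psi_{xx}(0,0)=\frac1\beta,\qquad \mu([0,q])\sim\kappa q\ \ (q\downarrow0),\qquad \kappa=\frac{\beta^5}{2}\Psi_{xxxx}(0,0)^2>0. \tag{2.1}$$
Define
$$q_h=\Big(\frac{3h^2}{2\beta^3\kappa}\Big)^{1/3},\qquad \mathcal V_N=\frac38Nh^2q_h=\frac38\Big(\frac{3}{2\beta^3\kappa}\Big)^{1/3}Nh^{8/3}.$$

Parameters may depend on $N$ unless they are called fixed. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $N$, and $a\asymp b$ if also $b\lesssim a$. For a random variable, $X\prec a$ means that $\|X\|_{L^n}\le C_na$ for every fixed $n$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-D})$ for every fixed $D$. The operator norm is $\|\cdot\|$.

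### 2.2 Slowly decaying magnetic field (Gaussian regime)

**Free energy.** Our main result is the following. It is proven in Section 7.2.

**Theorem 2.1 (Free energy fluctuations).** *Suppose that $h\to0$ and $h\ge N^{-1/4+c}$ for a fixed $c>0$. Then $\operatorname{Var}F_N\sim\mathcal V_N$, and $\mathcal V_N^{-1/2}(F_N-\mathbb EF_N)$ converges in distribution to a standard normal variable.*

**Overlap between two replicas.** Take two copies of the model with the same $\zeta$, whose couplings are jointly Gaussian with correlation $t$. Let $R=N^{-1}\sigma\cdot\sigma'$ be the overlap of independent samples from the two Gibbs measures. For $\lambda>0$, let $\xi(\lambda)$ be the root in $(0,1)$ of
$$\xi^3-3(1+\lambda)\xi+2=0 .$$

**Theorem 2.2 (Replica overlap).** *Under the assumptions of Theorem 2.1, suppose that $(1-t)/(\beta\kappa q_h^2)\to\lambda\in(0,\infty)$. Then $\mathbb E\langle(R/q_h-\xi(\lambda))^2\rangle\to0$, where $\langle\cdot\rangle$ is the Gibbs expectation.*

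This is proven in Section 7.3.

### 2.3 Rapidly decaying magnetic field

The next theorem, proven in Section 7.2, shows that the exponent $1/4$ in Theorem 2.1 cannot be increased.

**Theorem 2.3 (Order of fluctuations).** *For every sequence $h\to0$,*
$$\operatorname{Var}F_N=N^{o(1)}\big(N^{1/3}+Nh^{8/3}\big).$$

The case $h=0$ is the variance exponent of [17]. We do not identify the limiting law for $0<h\le N^{-1/4+o(1)}$.

**Corollary 2.4 (Uniform field).** *Theorems 2.1 and 2.3 also hold for $\zeta_i\equiv1$, provided that $h=o(N^{-3/16})$.*

## 3 Results from spin glass theory

A *path* is a pair $\gamma=(b,p)$ of bounded, nonnegative, nondecreasing, right-continuous functions on $[0,1)$. Their argument is called the *level*.

Suppose first that $b$ and $p$ are step functions. Let $Z_u=(G_u,\zeta_u)\in\mathbb R^{N\times N}\times\mathbb R^N$ be a Gaussian process with independent increments and independent entries, of variances $b(u)$ and $p(u)$. Start from
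$$\log\Big(2^{-N}\sum_\sigma\exp\big((2N)^{-1/2}\sigma^TG_{1-}\sigma+\zeta_{1-}\cdot\sigma\big)\Big).$$
Integrate out the increments in decreasing order of level, using $s^{-1}\log\mathbb E\exp(s\,\cdot)$ at level $s>0$. Let $\Phi_u(Z_u)$ be the result of integrating out all levels above $u$. We call $Z_0$ the *root*, and set
$$f(\gamma)=N^{-1}\mathbb E\Phi_0-\tfrac14b(1-)-\tfrac12p(1-).$$
For the constant path $\gamma_h=(\beta^2,h^2)$, write $F=\Phi_0$. This is $F_N$ up to a constant and an independent normal variable of variance $\beta^2/2$. It suffices to prove the theorems for $F$.

Under the *planted law* the root is Gaussian, the increment at level $s$ is tilted by $e^{s\Phi_s}$, and $\sigma$ is finally drawn from the Gibbs measure. Let $\mathcal F_u$ be generated by the levels up to $u$. Replicas *separate* at $u$ if they share these levels and are conditionally independent afterwards. They may also share only an independent summand of the root.

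General paths are limits of step paths at fixed $N$. The spatial derivatives of $\Phi_u$ are bounded uniformly in the path, so the statements below pass to this limit. A jump is revealed continuously at constant level.

Put $x=\sigma/\sqrt N$ and $R_{ab}=x^a\cdot x^b$. Define
$$m_u=\mathbb E[x|\mathcal F_u],\quad Q_u=\mathbb E[xx^T|\mathcal F_u],\quad \mathsf C_u=Q_u-m_um_u^T,\quad \mathsf H_u=u\mathsf C_u+\int_u^1\mathbb E[\mathsf C_s|\mathcal F_u]\,ds .$$
The matrix $\mathsf H_u$ is the Hessian of $\Phi_u$ in a source coupled to $x$. It satisfies $\mathbb E[\mathsf H_s|\mathcal F_u]\preceq \mathsf H_u$ for $s\ge u$. For two replicas that separate at $u$, write
$$q(u)=\mathbb E_uR,\qquad q_2(u)=\mathbb E_uR^2,\qquad V=q_2-q^2 .$$
Finally, let $L_u=x\cdot m_u-|m_u|^2/2$.

**Proposition 3.1** ([17, Section 2], extending [2, Section 2]).

1. *For any prior on the cube, $\delta f=-\frac14\int q_2\,\delta b\,du-\frac12\int q\,\delta p\,du$.*
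2. *The trace of the quadratic variation of $m$ grows at least as fast as $N\operatorname{tr}\mathsf H_u^2\,dp(u)$.*
3. *For deterministic $k$ and $n\ge2$,*
$$\Big\|\int k_u(L_u-\mathbb EL_u)\,du\Big\|_n^2\le C_n\Big\|\int k_u^2\,(x-m_u)^T\mathsf H_u(x-m_u)\,du\Big\|_{n/2}. \tag{3.1}$$
4. *Given a finite tree of replicas, let $\sum_c$ be the signed sum over the positions of a new replica $c$. The weights are $1$ on each leaf, $-ds$ along each edge, and $(1-d)s$ at a fork of level $s$ with $d$ branches. The subtree above a point of level $s$ has total weight $s$. Iterated sums do not depend on their order and have bounded total variation. Apart from coincidences and the given forks, their separation levels have bounded densities. If the covariance of the energies of $c$ and $d$ has derivative $U_{cd}$ in a parameter $\alpha$, then for any function $X$ of the spins,*
$$\partial_\alpha\mathbb E_\alpha X=\tfrac12\sum_{c,d}\mathbb E_\alpha[XU_{cd}]. \tag{3.2}$$
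*A constant on the diagonal $c=d$ contributes nothing.*

Part (1) gives Guerra's sum rule [12]. If $\gamma'=\gamma+(-\tau,\tau r)$ is a path and $\tau>0$, then
$$\mathcal D(\gamma,\gamma'):=f(\gamma')-f(\gamma)+\frac14\int\tau r^2=\frac14\int_0^1d\alpha\int\tau\,\mathbb E_{\alpha,u}(R-r)^2du\ \ge0. \tag{3.3}$$
Here $\alpha$ parametrizes the segment from $\gamma$ to $\gamma'$. The function $r$ need not be monotone.

We use two facts about the law of $F$. First, if $X$ is a convex Lipschitz function of a Gaussian vector, then $\lambda^{-1}\log\mathbb Ee^{\lambda X}$ is convex in $\lambda$ [8]. Hence
$$\lambda^{-1}\log\mathbb Ee^{\lambda X}\ge\mathbb EX+\tfrac\lambda2\operatorname{Var}X,\qquad\lambda>0. \tag{3.4}$$
Second, the sum of $F$ and an independent standard exponential variable has a log-concave density. The argument is that of [2, Proposition 5.1]. The density at $a$ is $e^{-a}\mathbb E[e^F\mathbf 1_{F\le a}]$. By gauge symmetry, $e^F$ can be replaced by the weight of one configuration, and Prékopa's theorem [20] applies. In particular, if $\operatorname{Var}F\to\infty$, then $F-\mathbb EF$ has exponential tails on the scale $\mathbb E|F-\mathbb EF|$.

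The next two lemmas are proven in the appendix. The second is a variant of an estimate in [2, Section 3].

**Lemma 3.2.** *Let $0<u<u'$, $v=p(u')-p(u)>0$ and $\bar m=v^{-1}\int_u^{u'}m\,dp$. For every vector $e$,*
$$\mathbb E[\exp(e\cdot(x-\bar m))\,|\,\mathcal F_u]\le\exp\big(2|e|^2/(Nvu^2)\big).$$

**Lemma 3.3.** *Let $I\subset[u_0,2u_0]$ be an interval on which $q$ oscillates by at most $\Delta$, and on which $\mathbb E\operatorname{tr}\mathsf H_u^2\le a$ almost everywhere. Then*
$$\int_IV\,du\lesssim\Delta^2|I|+au_0^{-1}\log N+N^{-10}.$$

## 4 Regularized paths

Fix $\varepsilon\in(0,1/24)$ and put $y_{\min}=N^{-1/6+4\varepsilon}$. The *lift* of $\gamma$ by $(s,z)$ is the path $(b-s\mathbf 1_{[0,z)},p)$. Its cost is
$$\Xi_\gamma(s,z)=f(b-s\mathbf 1_{[0,z)},p)-f(b,p)\ge0 .$$
We say that $\gamma$ is *regular at $z$* if
$$\frac12\le\frac{4\,\Xi_\gamma(s,z)}{s\int_0^zq_*^2}\le2\qquad\text{whenever}\quad \frac{N^{4\varepsilon}}{Nz^4}\le s\le N^{-\varepsilon}z^2. \tag{4.1}$$
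By (2.1), $\int_0^zq_*^2\asymp z^3$.

A *small perturbation at scale $y$* decreases $b$ by at most $N^{-c}y^2$ and increases $p(u)$ by at most $N^{-c}y^2(u+y)$, for some fixed $c>0$. A sequence of paths is *regular above $y$* if, for each $c$ and all large $N$, all of its small perturbations are regular at every $z\in[y,1]$. For $y>1$ this condition is empty. We assume regularity in this section and verify it in Section 6. The paths from which we start always converge uniformly to $(\beta^2,0)$.

### 4.1 Optimized interpolation

For $y_{\min}\le y\le\log N$, let
$$P(r)=y\log(1+r/y),\qquad S(r)=P(r)/r .$$
If $r$ is a nondecreasing function and $\theta\le b(0)$, then $\gamma+\theta(-S(r),P(r))$ is a path. The following lemma is proven in the appendix.

**Lemma 4.1.** *Suppose that $p'>0$ almost everywhere. Then $\mathcal D(\gamma,\gamma+\theta(-S(r),P(r)))$ has a minimizer among nondecreasing $r:[0,1)\to[0,3]$. At the minimizing path, for almost every level,*
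$$r\le2,\quad 0\le r-q\le\frac{V}{r+y},\quad V\lesssim(r+y)^2,\quad \mathbb E\operatorname{tr}\mathsf H^2\lesssim\frac{(r+y)\log N}{N\theta y}.$$
*The minimum $D(\theta)$ is Lipschitz, $D(0)=0$, and $D'(\theta)\le\frac12\int S(r)V\,du$ almost everywhere.*

**Proposition 4.2.** *Let $\gamma$ be regular above $y$. Suppose that $\theta\le\min(y^2,b(0))$ and $K:=N\theta y^4\ge N^{4\varepsilon}$. Put*
$$\mathcal E=\theta y^3K^{-1/3}\log N+\frac{N^{4\varepsilon}}{Ny}.$$
*There are a small perturbation $\gamma^\circ$ of $\gamma$, obtained by lifts and by adding $N^{-2}u$ to $p$, and a nondecreasing function $r(u)\lesssim u+y$, with the following properties. For $\tau=\theta S(r)$ and $\gamma^*=\gamma^\circ+(-\tau,\tau r)$,*
$$|f(\gamma^\circ)-f(\gamma)|+\mathcal D(\gamma^\circ,\gamma^*)\lesssim\mathcal E. \tag{4.2}$$
*Moreover, if $s=o(\theta y/(y+z))$, then*
$$\Xi_\gamma(s,z)\le\frac{s+o(s)}{4}\int_0^zr^2+C\mathcal E,\qquad \Xi_{\gamma'}(s,z)\ge\frac{s-o(s)}{4}\int_0^zr^2-C\mathcal E. \tag{4.3}$$
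*Here $\gamma'$ is either $\gamma^*$, provided its lift is a path, or a path whose lift by $(s,z)$ is $\gamma$.*

**Proof.** Put $B=\theta y^3K^{-1/3}$. For $z_i=2^iy\le1$, let $s_i=z_i^{-3}(B+N^{4\varepsilon-1}/z_i)$. These pairs lie in the range (4.1). Define $\gamma^\circ$ by applying all of these lifts and adding $N^{-2}u$ to $p$. Using (4.1) one lift at a time gives $|f(\gamma^\circ)-f(\gamma)|\lesssim\mathcal E$.

For $\theta'\le\theta$, apply Lemma 4.1 to $\gamma^\circ$ with strength $\theta'$. Put $y'=y(\theta/\theta')^{1/2}$ and $\tau=\theta'S(r)$. Suppose that $D(\theta')\le B$. We claim that
$$r(u)\lesssim u+y'. \tag{4.4}$$
Take $z_i\ge y'$, and let $\gamma_i$ be $\gamma^\circ$ with the $i$th lift undone. Applying (3.3) from $\gamma_i$ to the minimizing path gives
$$\frac{s_i}4\int_0^{z_i}\frac{r^2\tau}{\tau+s_i}\le\Xi_{\gamma_i}(s_i,z_i)+B\lesssim s_iz_i^3 .$$
We have $s_i\lesssim\theta'y/z_i$ and $\tau\ge\theta'y/(r+y)$. The integrand is therefore $\gtrsim z_ir$ wherever $r\ge z_i$. Thus $r(z_i/2)\lesssim z_i$, which proves (4.4).

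Next consider the interval $I$ on which $u\in[u_0,2u_0]$ and $r+y\in[z,2z]$. Let $K'=N\theta'yzu_0^2$. If $K'\ge1$, cut $I$ into $O(K'^{1/3})$ intervals on which $q$ oscillates by at most $zK'^{-1/3}$, and apply Lemma 3.3. Otherwise use $V\lesssim z^2$. In both cases,
$$\int_I\tau V\lesssim\theta'yzu_0\min(1,K'^{-2/3})\log^3N+\theta'N^{-8}.$$
If $z\lesssim y'$, bound the minimum by $K'^{-1/2}$. Otherwise $u_0\gtrsim z$ by (4.4), and we use $K'^{-2/3}$ together with $N\theta'yy'^3\ge1$. Either way, the first term is $\lesssim(\theta'yy'/N)^{1/2}\log^3N$. Levels below $N^{-10}$ are negligible, and summing over dyadic $u_0$ and $z$ gives
$$\theta'D'(\theta')\lesssim(\theta'/\theta)^{1/4}\,\theta y^3K^{-1/2}\log^5N .$$
Hence $D=o(B)$ for as long as $D\le B$, and so up to $\theta'=\theta$. The minimizer at $\theta'=\theta$ satisfies (4.2).

For the first inequality in (4.3), apply (3.3) from the lift of $\gamma^\circ$ to $\gamma^*$. For the second, apply it from $\gamma^\circ$ to the lift of $\gamma^*$, or from $\gamma^\circ$ with the $(s,z)$ lift undone to $\gamma^*$. On $[0,z)$ these replace $\tau r^2$ by $\tau^2r^2/(\tau\mp s)$. Now use (4.2) and the fact that lifts increase $f$. ∎

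### 4.2 Descent to small lifts

At scale $y$ we consider lifts with $z\asymp y$ and
$$N^{4\varepsilon-1}y^{-4}\lesssim s\lesssim N^{-\varepsilon}y^2. \tag{4.5}$$

**Lemma 4.3.** *Let $y_{\min}\le y\le1$ and $z\asymp y$. Consider a family of sequences of paths that are regular above $y\log N$, and suppose that the family is closed under small perturbations at scale $y$. Suppose that*
$$4\Xi_\gamma(s,z)/s=a_N+o(y^3)$$
*for every member and every $s\ge N^{-3\varepsilon}y^2$ in the range (4.5). Then this holds throughout (4.5).*

**Proof.** Let $s<N^{-3\varepsilon}y^2$ and $s^+=N^\varepsilon s$. Apply Proposition 4.2 at scale $y\log N$ with $\theta=s^+\log N$. Then $\mathcal E=o(sy^3)$, and $\gamma^*$ belongs to the family. By (4.3),
$$\frac{\Xi_\gamma(s,z)}{s}\le\frac14\int_0^zr^2+o\Big(y^3+\int_0^zr^2\Big)\le\frac{\Xi_{\gamma^*}(s^+,z)}{s^+}+o\Big(y^3+\int_0^zr^2\Big).$$
So the claim for $s^+$ gives the upper bound for $s$. For the lower bound, apply the proposition to the lift $\tilde\gamma$ of $\gamma$ by $(s,z)$. The same inequalities then bound $\Xi_\gamma(s,z)/s$ from below by $(1-o(1))\Xi_{\tilde\gamma}(s^+,z)/s^+-o(y^3)$. A bounded number of such steps covers (4.5). ∎

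**Lemma 4.4.** *Suppose that $\gamma\to(\beta^2,0)$ uniformly, $z\asymp1$, and $s$ satisfies (4.5) with $y=1$. Then $4\Xi_\gamma(s,z)/s=\int_0^zq_*^2+o(1)$.*

**Proof.** By Lemma 4.3 we may assume that $s\ge N^{-3\varepsilon}$. Apply Proposition 4.2 with $y=\log N$ and $\theta=b(0)$. Then $\mathcal E=o(s)$, $r\le1+o(1)$ and $\gamma^*=(0,\beta^2r)+o(1)$. By (4.2),
$$f(0,\beta^2r)+\frac{\beta^2}4\int r^2=f(\beta^2,0)+o(1).$$
Up to the constant $\beta^2/4$, the left side is the Parisi functional of the measure with quantile function $r$. The Parisi formula and uniqueness give $r\to q_*$ in $L^2$. The same holds for the lift of $\gamma$, and (4.3) completes the proof. ∎

### 4.3 Test paths

We now give $p$ a positive density at every level. For a large fixed $L$, put $y_j=L^jy$, and define $J$ by $y_J\in(L^{-2},L^{-1}]$. The *blocks* are $[0,y_1),[y_1,y_2),\dots,[y_J,1)$, numbered from $0$.

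**Proposition 4.5.** *In Proposition 4.2, suppose that $y\to0$ and $K\ge N^{8\varepsilon}$. Then $r(u)\asymp u$ for $u\ge y$, and $r\to q_*$ in $L^2$. For every large fixed $L$ and $1/\log N\le\eta\le\eta_0(L)$, there is a path $\hat\gamma=(\hat b,\hat p)$, called a test path, with the following properties.*

(a) *We have $0\le b-\hat b\lesssim\theta$, $b(0)-\hat b(0)\asymp\theta$, $0\le\hat p-p\lesssim\theta(u+y)$ and $\mathcal D(\gamma^\circ,\hat\gamma)\lesssim\theta y^3$.*

(b) *Across block $j$, the function $\hat p$ increases by $\gtrsim\theta y$, and its density there is $\gtrsim\eta K/(Ny_j^4)$.*

(c) *For $y\le z\le1$, the planted law of $\hat\gamma$ satisfies*
$$\int_0^z\mathbb E_u(R-r(u))^2du\lesssim\frac{\eta^2y^2z}{\log(1+z/y)}. \tag{4.6}$$

**Proof.** Here $\mathcal E\lesssim\theta y^3N^{-2\varepsilon}$. Take $s=N^{-\varepsilon}\theta y/z$ in (4.3). By (4.1), $\int_0^zr^2\gtrsim z^3$ for $z\ge y$, so $r(z)\asymp z$. For fixed $z$, Lemma 4.4 applies to both $\gamma$ and $\gamma^*$, so $\int_0^zr^2\to\int_0^zq_*^2$. Since $r$ is monotone, $r\to q_*$.

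For large $L$, the function $\tau r=\theta P(r)$ therefore increases by $\asymp\theta y$ across each block. Let $\pi$ be its linear interpolation between the endpoints of the blocks. On block $j$ put $w=\frac12\eta L^{-2j}(\pi-\tau r)$. Then $\gamma'=\gamma^\circ+(-\tau/2,\tau r/2+w)$ is a path, and $\int w^2/\tau\lesssim\eta^2\theta y^3$. From the definition of $\mathcal D$,
$$\mathcal D(\gamma^\circ,\gamma')+\mathcal D(\gamma',\gamma^*)=\mathcal D(\gamma^\circ,\gamma^*)+\int w^2/\tau\lesssim\eta^2\theta y^3 .$$
By (3.3), some $\hat\gamma$ on the second half of the segment from $\gamma^\circ$ to $\gamma'$ satisfies $\int\tau\,\mathbb E_u(R-r)^2\lesssim\eta^2\theta y^3$. On $[0,z)$ we have $\tau\gtrsim\theta(y/z)\log(1+z/y)$, which gives (c). Properties (a) and (b) follow from the construction. ∎

Put $M=N\theta y=K/y^3$. Fix $1\le j<J$, and let $z=y_j$ and $\Delta=zN^{-\varepsilon}$. A level $u\in(\Delta,z/2)$ is *good* if $q(u+\Delta)-q(u-\Delta)\le zN^{-\varepsilon/2}$. By (4.6) we have $q(z)\lesssim z$, so the levels below $z/2$ that are not good have measure $o(z)$. The following lemma is proven in the appendix.

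**Lemma 4.6.** *For a test path, let $x$ and $x'$ be replicas that separate at a level at most $z$.*

1. *For $s\ge Lz$, we have $(x-m_s)\cdot x'\prec(Ms)^{-1/2}$.*
2. *We have $|x\cdot x'|\le Cz$ w.o.p.*
3. *If $u\asymp z$ is good and is not below the separation level, then*
$$|m_u|^2-q(u)\prec zN^{-\varepsilon/2},\qquad \mathbb E[(x\cdot x'-m_u\cdot m_u')^2|\mathcal F_u,\mathcal F_u']\prec z^2N^{-\varepsilon/2}.$$

## 5 Cavity equations

In this section $(b,p)$ is a test path with $|\beta^2-b|\lesssim y^2$ and $p(u)\lesssim y^2(u+y)$. Fix $z=y_j$, smaller than a small constant, and a good level $u\in(z/4,z/2)$. By (4.6), $q(u)\asymp z$.

The observed replicas form a left and a right group. Replicas in the same group separate at $u$. The two groups share the variances $b'$ and $p'$, in one of two ways. Either they separate at a level $u'\in(0,u)$, so that $(b',p')=(b(u'),p(u'))$. Or they share only part of the root, so that $b'\le b(0)$ and $p'\le p(0)$, and we put $u'=0$.

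A *cluster* is a maximal family of replicas that are still together after level $u$. It contains at most one observed replica, after which it is named.

### 5.1 Expansion along one overlap

Write $\omega_a=\sigma^a_N$, and from now on omit the last coordinate from $x^a$. This changes overlaps by at most $1/N$. The field acting on the last spin has covariance $K_{cd}=b_{cd}R_{cd}+p_{cd}$, where $b_{cd}$ and $p_{cd}$ are the variances shared by $c$ and $d$.

For $0\le\alpha\le\alpha'\le1$, let $\nu_{\alpha,\alpha'}$ be the planted law in which this covariance is replaced as follows.

- For $c,d$ in different clusters, it is $\alpha K_{cd}$.
- For $c,d$ that separate at $s>u$, it is $\alpha'K_{cd}+(1-\alpha')(b(s)r(s)+p(s))$.

The variance missing below $u$ is revealed at level $u$, just after the separation. Put $\nu=\nu_{0,1}$.

By (3.2), a derivative in $\alpha$ inserts a *long edge* $K_{cd}\omega_c\omega_d$ between two clusters. A derivative in $\alpha'$ inserts a *short edge* $b(s)(R_{cd}-r(s))\omega_c\omega_d$ inside a cluster.

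Edges are bounded. By Gronwall's inequality, the expectations of a nonnegative function of the spins under any two of these laws are therefore comparable. Conditional means can be represented by additional replicas, so Lemma 4.6 and (4.6) transfer to all of these laws. When $\alpha=0$, write $m,Q,\mathsf C$ for the conditional moments at level $u$ on the left, and use primes on the right. We obtain the following.

* **(E1)** Overlaps between different clusters are $O(z)$ w.o.p.
* **(E2)** If $a$ and $c$ lie in different clusters, call $(x^a-m^a_s)\cdot x^c$ a *fluctuation after $s$*. It is $\prec(Ms)^{-1/2}$ for $s\ge Lz$.
* **(E3)** Both $\|\mathsf C\|$ and $|m|^2-q(u)$ are $\prec zN^{-\varepsilon/4}$. Indeed, their squares are at most the conditional expectation of $(R-q(u))^2$.
* **(E4)** A short edge has $L^2$ norm $\lesssim\eta y/\sqrt{\log(1/y)}$, with respect to the law and the total variation of the replica sum.

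Under $\nu_{0,0}$ the $x^a$ form a hierarchy of $N-1$ spins. Let $\bar{\mathsf H}=\int_u^1\mathbb E[\mathsf C_s|\mathcal F_u]\,ds$ under this law. By Lemma 3.2, the integrand has norm $\lesssim(Ms^2)^{-1}$ for $s\ge Lz$. Its norm is always at most $\|\mathsf C\|$. Thus
$$\|\bar{\mathsf H}\|\prec z^2N^{-\varepsilon/4}. \tag{5.1}$$

Under $\nu_{0,0}$ the $\omega_a$ are independent of the $x^a$, and independent between clusters. Let $\psi$ be the free energy of the last spin in one cluster, as a function of an added field. Put $\chi=\psi''(0)$. Differentiating in this field gives
$$\sum_{c_1,\dots,c_l\in1}\nu_{0,0}[\omega_1\omega_{c_1}\cdots\omega_{c_l}]=\psi^{(l+1)}(0). \tag{5.2}$$
Without the factor $\omega_1$, the sum equals $e^{-u\psi}(e^{u\psi})^{(l)}$ at $0$. This is $O(u)$, and it is $u\chi$ for $l=2$. If $z\to0$, then $\psi^{(l)}(0)\to\partial_x^l\Psi(0,0)$ for $l\ge1$, because $r\to q_*$.

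Now let $T=\nu[R_{12}X]$. Here $X$ is a product of $k-1$ overlaps of observed replicas, and is linear in each of $x^1$ and $x^2$. By symmetry between sites,
$$\nu_{1,1}[(\omega_1\omega_2-R_{12})X]=O(N^{-1}z^{k-2}).$$
Expand in $\alpha$ about $0$. At $\alpha=0$ the sign of $\omega$ can be reversed in any one cluster, so each cluster must carry an even number of factors $\omega$. This gives
$$T=b_{12}\sum_{c\in1,\,d\in2}\nu[\omega_1\omega_c\omega_2\omega_dR_{cd}X]+T_1+T_2+T_3+T_4+O(N^{-1}z^{k-2}), \tag{5.3}$$
with the following terms.

* $T_1$ is the first sum with $p_{12}$ in place of $b_{12}R_{cd}$.
* $T_2$ has two long edges $K_{ce}K_{e'd}$, where $c\in1$, $d\in2$, and $e,e'$ lie in a third cluster. Its combinatorial coefficient is $1$.
* $T_3$ consists of $\omega_1\omega_2X$ with three long edges, and $-R_{12}X$ with two.
* $T_4$ consists of the Taylor remainders, with four and three long edges respectively.

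Under $\nu$, define
$$A=\sum_{c\in1}\mathbb E[\omega_1\omega_c\,x^1(x^c)^T|\mathcal F_u],\qquad D=A-\chi Q .$$
The matrix $A$ is *symmetric*, because the pair $(1,c)$ is exchangeable given its separation level. Also $\|D\|\lesssim\|Q\|$.

After conditioning on level $u$, each of the replicas $1$ and $2$ contributes a letter $Q$ or $Q'$ to $T$. Let $d_1$, $d_2$ and $d_{12}$ be the results of replacing the first, the second, or both of these letters by the corresponding $D$. The first term of (5.3) then equals
$$b_{12}\big(\chi^2T+\chi d_1+\chi d_2+d_{12}\big). \tag{5.4}$$
We never estimate $d_1$ and $d_2$. By the symmetry of $A$, the same $d_1$ arises from both overlaps that contain $x^1$, and this lets us eliminate it.

Two reductions are used in both subsections below.

*Reduction of $d_{12}$.* Put $\bar q_{1c}=\nu_{0,0}[\omega_1\omega_c]\in[0,1]$. Then
$$d_{12}=\sum_{c\in1,\,d\in2}\nu\big[(\omega_1\omega_cx^c-\bar q_{1c}x^1)\cdot(\omega_2\omega_dx^d-\bar q_{2d}x^2)\,X\big].$$
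Expand in $\alpha'$ about $0$, with a remainder of second order. At $\alpha'=0$, if cluster $1$ contains no short edge, it contributes the letter
$$\hat{\mathsf H}=\int_u^1\bar q(s)\,\mathbb E[\mathsf C_s|\mathcal F_u]\,ds\preceq\bar{\mathsf H},$$
which is an integral of products of two fluctuations. The same holds for cluster $2$. So $d_{12}$ is a sum of three kinds of terms:

- a term with two letters $\hat{\mathsf H}$;
- terms with one such letter and one short edge;
- terms with two short edges.

*Reduction of $T_2$ when the third cluster contains an observed replica $a$.* First replace $\nu$ by $\nu_{0,0}$, which costs one short edge. Then replace $x^e$ and $x^{e'}$ by $x^a$. After this, the sum over $e,e'$ is exactly $u\chi$. To bound the second error, let $s$ be the first separation level among $a,e,e'$, and expand the three vectors about $m_s$. The terms without a fluctuation cancel. Those with one fluctuation have mean zero. The error is therefore an integral over $s$ of terms with at least two fluctuations after $s$.

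### 5.2 The equation at the smallest scale

Here $z=Ly$. We assume that $|\beta^2-b'|\lesssim y^2$, and that either $u'=0$ or $u'\asymp y$ is good. For fixed $n$ and $l$, we use the chain
$$T=\nu\big[(m\cdot m')^l\,m^TQ^nQ'^{\,n}m'\big],\qquad k=2n+l+1 .$$

**Lemma 5.1.** *Let the replicas $1$ and $2$ represent adjacent matrices in this chain, and let them separate at $s\in\{u',u\}$. Then*
$$T=b_{12}(\chi^2T+\chi d_1+\chi d_2)+\nu\Big[X\Big(\frac{p_{12}}{\beta^2}+\frac{\beta\kappa}{3}R_{12}^3-\beta\Lambda\Big)\Big]+o(y^{k+2}), \tag{5.5}$$
*where $\Lambda=2R_{12}\int_s^uq+sR_{12}^2+\int_0^sq^2$.*

**Proof.** By Lemma 4.6(3), two replicas that separate at a good level $v\asymp y$ have overlap $q(v)+o(y)$ in $L^2$. If $u'=0$, all overlaps between the two sides agree up to $o(y)$ in $L^2$. These statements exclude only attachment levels of measure $o(y)$. Hence, in a term of size $y^{k+2}$, we may pass to $\nu_{0,0}$, replace the overlaps by these common values, and use (5.2).

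This gives $T_1=p_{12}\beta^{-2}\nu[X]+o(y^{k+2})$. In $T_3$, a cluster that meets a long edge but carries no observed factor $\omega$ contributes $O(u)$. Only the triple edge between clusters $1$ and $2$ survives. Its coefficient is $\frac16\Psi_{xxxx}(0,0)^2(\beta^2R_{12})^3=\frac{\beta\kappa}{3}R_{12}^3$. Also $T_4=O(y^{k+3})$, and $N^{-1}=o(y^4)$.

Next, $d_{12}=o(y^{k+2})$. For the term with two letters $\hat{\mathsf H}$, this follows from (5.1). For the others, each short edge is $o(y)$ by (E4), and the integral of two fluctuations is $O(y^3)$ by (E1) and (E2).

In the reduction of $T_2$, the short edge costs $o(y^{k+2})$. The levels $s\le Lz$ have measure $O(y)$, and there the integrand changes by $o(y^{k+1})$. The levels above $Lz$ cost $O(y^{k-1}M^{-1}\log N)=o(y^{k+2})$.

Thus an observed third cluster has weight $u$, while a new cluster has the weight of its attachment point. In both cases the factor is $\chi^3K_{1e}K_{e2}$. The observed clusters and the forks at $u$ combine to the weights of the tree spanned by $1$ and $2$. These are $-s$ at its fork and $-dv$ along its edges below $u$. The sum is $-\chi^3\beta^4\Lambda$, and $\chi\to1/\beta$. ∎

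**Proposition 5.2 (Cavity equation).** *There is a number $a=O(y^2)$, independent of the way the two groups separate, such that the overlap $R$ between the groups satisfies*
$$p'-(\beta^2-b')R=\beta^3\Big(aR+\int_0^{u'}(R-q(s))^2ds-\frac\kappa3R^3\Big)+o(y^3) \tag{5.6}$$
*in probability.*

**Proof.** Take $n=2n_0+2$ with $n_0\varepsilon>4$. Let $d_i$ correspond to the $i$th letter $Q$. Since $q(u)\asymp y$, applying (5.5) inside the left group gives
$$\chi^2T+\chi(d_i+d_{i+1})=\mathfrak aT+o(y^{k+2}),\qquad 1\le i<n. \tag{5.7}$$
The number $\mathfrak a=\beta^{-2}+O(y^2)$ depends only on the path and on $u$.

The second eigenvalue of $Q$ is at most $\|\mathsf C\|$. The projection onto the top eigenvector cancels in the following difference, so
$$\|Q^{n_0}DQ^{n_0+1}-Q^{n_0+1}DQ^{n_0}\|\lesssim\|Q\|^{n_0+2}\|\mathsf C\|^{n_0}.$$
By (E3), $d_{n_0+1}-d_{n_0+2}=O(N^{-1}y^k)$. Together with (5.7), this shows that
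$$\chi^2T+2\chi d_i=\mathfrak aT+o(y^{k+2})\qquad\text{for every } i .$$
The same holds on the right.

Now apply (5.5) to the overlap joining $Q^n$ to $Q'^{\,n}$. Its first term becomes $b'\mathfrak aT$. Since $1-b'\mathfrak a=O(y^2)$, we may replace $X$ by $q(u)^{2n}R^l$. Put
$$\beta^3a=\beta^2(1-\beta^2\mathfrak a)+2\beta^3\int_0^uq .$$
If $\Pi(R)$ is the difference of the two sides of (5.6), without the error term, we obtain $\nu[R^l\Pi(R)]=o(y^{l+3})$. Taking $l=0,\dots,3$ gives $\nu[\Pi(R)^2]=o(y^6)$. This bound transfers to $\nu_{1,1}$. ∎

### 5.3 Weakly correlated disorder

**Proposition 5.3.** *Let $\eta=1/\log N$. Suppose that two replicas share a fraction $t$ of both root variances. If $1-t\ge C_1y^2$ for a large fixed $C_1$, then*
$$\mathbb ER^2\lesssim\frac{y^6}{(1-t)^2}+\frac{\eta^2y^4}{1-t}.$$

**Proof.** Put $\rho^2=\mathbb ER^2+y^6$. Call an overlap or a long edge *crossing* if it joins the two sides. A crossing factor has $L^2$ norm $\lesssim\rho$. It is also $O(y)$ w.o.p., by Lemma 4.6 with $j=1$.

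Put $\mathfrak h=y^2N^{-3\varepsilon}$. By Propositions 3.1(2) and 4.5(b), some level $u_0\le y$ has $\mathbb E\operatorname{tr}\mathsf H_{u_0}^2\le\mathfrak h^2$. Hence $\mathbb E\operatorname{tr}(\mathsf H_u\mathsf H_u')\le\mathfrak h^2$. The trace of a product of two covariances is the mean square of a function of four replicas, so this bound transfers to the interpolated laws:
$$\nu_{0,0}[\operatorname{tr}\bar{\mathsf H}\bar{\mathsf H}']\lesssim\mathfrak h^2,\qquad z^2\nu[\operatorname{tr}\mathsf C\mathsf C']\lesssim\mathfrak h^2,\qquad \nu_{0,0}[\operatorname{tr}\bar{\mathsf H}Q']\lesssim\mathfrak h\rho. \tag{5.8}$$
The last bound follows from the first by conditioning on the shared variables and applying Cauchy–Schwarz.

We use the cycle $T=\nu[\operatorname{tr}Q^2Q'^{\,2}]\ge0$, which has four overlaps. We claim that for each of them,
$$T=b_{12}(\chi^2T+\chi d_1+\chi d_2)+O(\mathfrak e),\qquad \mathfrak e=z^2\big(z^2\rho^2+y^3\rho+\eta^2y^4\big). \tag{5.9}$$
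Note that $z^3\eta y^2\rho$, $z^3\mathfrak h\rho$ and $N^{-1}z^2$ are all $O(\mathfrak e)$.

Every term of $T_2$ and $T_3$ has at least two crossing factors. If $R_{12}$ is not crossing, they are in $X$. Otherwise $X$ has one, and either $R_{12}$ or parity supplies another.

The same can be arranged for $T_4$. A term that lacks a second crossing factor is odd in the $\omega$ of the left side. It vanishes when the two sides share no part of the field on the last spin. Differentiating in this shared part supplies a crossing edge.

Consequently $T_3$, $T_4$, and the part of $T_2$ with a new third cluster are $O(z^4\rho^2)$. For the last of these we use that new clusters have weight $O(z)$. Also $T_1=O(z^4\rho^2+z^2y^3\rho)$.

In the reduction of $T_2$, the pieces are bounded as follows.

- The short edge costs $z^3\eta y^2\rho$.
- The main term and the levels $s\le Lz$ give $z^4\rho^2$.
- For $s>Lz$, a term with two crossing fluctuations is $\lesssim z^3\nu_{0,0}[\operatorname{tr}\bar{\mathsf H}Q']\lesssim z^3\mathfrak h\rho$.
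- Every other term with $s>Lz$ retains a crossing factor. By (E2) it is $\lesssim N^\varepsilon M^{-1}z^2\rho\le z^2y^3\rho$.

In $d_{12}$, two short edges give $z^2\eta^2y^4$. One short edge and one letter $\hat{\mathsf H}$ give $z^3\eta y^2\rho$ from the levels $s\le Lz$, and $N^\varepsilon M^{-1}zy\rho$ from the others. With two letters $\hat{\mathsf H}$, (5.1) gives w.o.p.
$$\operatorname{tr}(\hat{\mathsf H}^2Q'^{\,2})\lesssim z^3\operatorname{tr}(\bar{\mathsf H}Q'),\qquad |\operatorname{tr}(\hat{\mathsf H}\hat{\mathsf H}'Q'Q)|\lesssim z^3\big(\operatorname{tr}\bar{\mathsf H}\bar{\mathsf H}'\,\operatorname{tr}QQ'\big)^{1/2}.$$
Both have expectation $\lesssim z^3\mathfrak h\rho$ by (5.8). This proves (5.9).

Let $\Sigma=2\chi^2T+\chi(d_1+\dots+d_4)$. Adding (5.9) for the two overlaps within the groups gives $2T=b(u)\Sigma+O(\mathfrak e)$. Adding it for the two crossing overlaps gives $2T=tb(0)\Sigma+O(\mathfrak e)$. Since $b(0)\le b(u)$, we conclude that $(1-t)T\lesssim\mathfrak e$.

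Finally, $Q^2\succeq\frac12|m|^2mm^T-\mathsf C^2$. By (E3), it follows that $zQ\preceq C(Q^2+z\mathsf C)$ w.o.p. Condition on the shared variables and take Hilbert–Schmidt norms. With (5.8), this gives $z^2\rho^2\lesssim T+\mathfrak h^2+z^2y^6$. Therefore
$$(1-t)\rho^2\lesssim z^2\rho^2+y^3\rho+\eta^2y^4+(1-t)z^{-2}\mathfrak h^2 .$$
Choose $z=y_j$ with $z^2$ a sufficiently small multiple of $1-t$, and absorb the first term on the right. ∎

## 6 Regularity

**Proposition 6.1.** *Let $y\to0$, $y\ge y_{\min}$ and $h^2\lesssim y^3$. Let $\gamma$ be regular above $y$, with $b=\beta^2-o(y^2)$ and $p=h^2+o(y^2(u+y))$ uniformly. Then for $z\asymp y$ and $s$ in the range (4.5),*
$$\frac{4\,\Xi_\gamma(s,z)}{s}=\int_0^z\max(q_h,u/\kappa)^2du+o(y^3).$$

**Proof.** Pass to a subsequence on which $q_h/y\to q_0$. By Lemma 4.3 we may assume that $s\ge N^{-3\varepsilon}y^2$. Fix $L$ large and then $\delta$ small. Apply Proposition 4.5 with $\theta=\delta y^2$ and $\eta=\delta$, so that $\mathcal E=o(sy^3)$.

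We apply (4.3) to $\gamma$ and to its lift. By (4.6), it then suffices to show that $\hat q(u)=\lim q(yu)/y$ tends to $\max(q_0,u/\kappa)$ on $(0,\limsup z/y)$ as $\delta\to0$. Here $q$ belongs to the test path, and limits of monotone functions are taken along subsequences.

Let $\hat p$ and $\hat\tau$ be the limits of $p(yu)/y^3$ and $(\beta^2-b(yu))/y^2$ for the test path. Then $\hat p$ is strictly increasing and $\hat\tau$ is nonincreasing. Moreover, $\hat p=\frac23\beta^3\kappa q_0^3+O(\delta)$ and $\hat\tau=O(\delta)$. By Proposition 5.2, for almost every $u<L/4$,
$$E(\hat q(u))+\hat\tau(u)\hat q(u)=\hat p(u), \tag{6.1}$$
where
$$E(R)=\beta^3\Big(aR+\int_0^{L/4}(R-\hat q(s))_+^2ds-\frac\kappa3R^3\Big).$$
Equation (6.1) extends to one-sided limits.

Since $\hat p$ is strictly increasing, (6.1) shows that $R\mapsto E(R)+\hat\tau(u_0-)R$ is strictly smaller at $\hat q(u)$, for $u<u_0$, than at $\hat q(u_0-)$. Hence $E'(\hat q(u_0-))\ge-C\delta$. In the same way $E'(\hat q(u_0+))\ge-C\delta$, including at $u_0=0$.

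Suppose that $\hat q$ has a jump of size $g$. Across the jump $E'''=-2\beta^3\kappa$, so $E$ increases by at least $\beta^3\kappa g^3/6-C\delta$. By (6.1), it increases by $O(\delta)$. All jumps are therefore $O(\delta^{1/3})$.

Let $\delta\to0$. Since $r(u)\asymp u$, we have $\hat q(L/8)\ge cL$ with $c$ independent of $L$. So $a$ stays bounded, by (6.1). Let $q_-$ and $q_+\ge cL$ be the limits of $\hat q(0+)$ and $\hat q(L/4-)$. In the limit,
$$E=\tfrac23\beta^3\kappa q_0^3\ \text{ on }[q_-,q_+],\qquad E'(q_-)\ge0 .$$
The second condition says that $a\ge\kappa q_-^2$, and then the first gives $q_-\le q_0<q_+$.

On $(q_-,q_+)$ we have $E''=0$, which means that $|\{u:\hat q(u)\le R\}|=\kappa R$. So $\hat q(u)=\max(q_-,u/\kappa)$ for $u<\kappa q_+$. Finally, $E'(q_-)=0$ gives $a=\kappa q_-^2$, and the value of $E$ then gives $q_-=q_0$. As $L$ is arbitrarily large, this proves the claim. ∎

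Let $\mathcal C(\delta,z)$ be the set of paths with $\beta^2-\delta z^2\le b\le\beta^2$ and $p(u)\le\delta z^2(u+z)$.

**Proposition 6.2.** *There is $\delta_0>0$ such that, for large $N$ and all $z\in[y_{\min},1]$, every path in $\mathcal C(\delta_0,z)$ is regular at $z$.*

**Proof.** Otherwise the statement fails along a subsequence with some $\delta_N\to0$ in place of $\delta_0$. We may take $\delta_N\ge1/\log N$. Choose a failing pair $(\gamma,z)$ with $z$ larger than half the supremum of the failing scales.

By Lemma 4.4, $z\to0$. Put $y=2z$. Small perturbations of $\gamma$ lie in $\mathcal C(\delta_N,y)$, so $\gamma$ is regular above $y$ by the choice of $z$. Proposition 6.1 with $h=0$ gives
$$\frac{4\,\Xi_\gamma(s,z)}{s}\sim\frac{z^3}{3\kappa^2}\sim\int_0^zq_*^2 .$$
This contradicts the failure of (4.1). ∎

## 7 Proofs of the main results

Put $y=C_0\max(h^{2/3},y_{\min})$. For a large fixed $C_0$, Proposition 6.2 shows that $\gamma_h$ is regular above $y$. Let $\hat\gamma$ be its test path with $K=N^{8\varepsilon}$ and $\eta=1/\log N$. Then $\theta\le N^{-16\varepsilon}y^2$. Let $\hat F=\Phi_0(Z_0)$ for this path.

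### 7.1 Comparison with the test path

**Lemma 7.1.** *There is a coupling for which $\mathbb E|(F-\mathbb EF)-(\hat F-\mathbb E\hat F)|=o(\sqrt Ny^2)$.*

**Proof.** Let the two roots share a matrix of variance $\hat b(0)$ and a field of variance $h^2$. Let $\mathcal G$ be generated by these.

Condition on $\mathcal G$, regarding it as part of the prior. Apply (3.3) along the lifts that define $\gamma^\circ$, and then from $\gamma^\circ$ to $\hat\gamma$. For a deterministic $c_N$, the variable $\mathbb E[\hat F-F|\mathcal G]+c_N$ is nonnegative. By (4.2) and Proposition 4.5(a), its mean is
$$\lesssim N\theta y^3=N^{8\varepsilon}/y=o(\sqrt Ny^2).$$

It remains to bound the conditional variances. By the Gaussian Poincaré inequality,
$$\mathbb E\operatorname{Var}(\hat F|\mathcal G)\lesssim N\theta y\,q(0)\lesssim N\theta y^2 .$$
For $s=\beta^2-\hat b(0)\asymp\theta$, (3.4) and (4.1) give
$$\mathbb E\operatorname{Var}(F|\mathcal G)\le 2Ny^{-1}\Xi_{\gamma_h}(s,y)\lesssim N\theta y^2 .$$
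Both bounds are $o(Ny^4)$. ∎

**Lemma 7.2.** *Suppose that $h^{2/3}\ge y_{\min}$. For the test path, let two replicas share a fraction $t$ of the root matrix and a fixed fraction $t'$ of the root field. Suppose that $(1-t)/(\beta\kappa q_h^2)\to\lambda\in(0,\infty)$. Then $R/q_h$ converges in $L^2$ to the root $\xi(\lambda,t')\in[0,1)$ of*
$$\xi^3-3(1+\lambda)\xi+2t'=0 .$$

**Proof.** Proposition 6.1 applies to both $\gamma_h$ and $\gamma^*$. Use (4.3) with $s=N^{-\varepsilon}\theta$, and then (4.6). This gives $q(u)=\max(q_h,u/\kappa)+o(y)$ for $u\asymp y$.

Inserting this profile in (5.6) at a positive level gives $a=\kappa q_h^2+o(y^2)$. At the root, (5.6) is then the stated cubic for $R/q_h$, up to $o(1)$ in probability.

Lemma 4.6(3), at a good level below $\kappa q_h$, shows that $|R|\le q_h+o(y)$ in probability. The cubic is strictly decreasing on $[-1,1]$, so $R/q_h$ converges in probability. Lemma 4.6(2) gives convergence in $L^2$. ∎

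### 7.2 Free energy

Let $R_t$ be the overlap for the test path when the two roots have correlation $t$. Put
$$\Gamma=N\int_0^1\mathbb E\Big[\tfrac12\hat b(0)R_t^2+\hat p(0)R_t\,\Big|\,Z_0\Big]dt,$$
where $Z_0$ is the first root. Gaussian integration by parts gives
$$\mathbb E[(\hat F-\mathbb E\hat F)\varphi(\hat F)]=\mathbb E[\varphi'(\hat F)\Gamma],\qquad \operatorname{Var}\hat F=\mathbb E\Gamma .$$
We always have $\mathbb ER_t^2\lesssim y^2$. For a large fixed $\Lambda$, Proposition 5.3 gives
$$\int_0^{1-\Lambda y^2}\mathbb ER_t^2\,dt\lesssim y^4\Big(\frac1\Lambda+\frac1{\log N}\Big). \tag{7.1}$$
Hence $\operatorname{Var}\hat F\lesssim Ny^4$, and the field term of $\Gamma$ is $O(Ny^5)$ in $L^1$. By Lemma 7.1 and log-concavity,
$$F-\mathbb EF\prec\sqrt Ny^2. \tag{7.2}$$

**Proof of Theorem 2.1.** Take $\varepsilon\le c/6$, so that $y\asymp q_h$. By (7.1) and Lemma 7.2,
$$\frac{\Gamma}{Nq_h^4}\to\frac{\beta^3\kappa}{2}\int_0^\infty\xi(\lambda)^2d\lambda\qquad\text{in }L^1 .$$
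The cubic gives $\lambda=\frac{2}{3\xi}-1+\frac{\xi^2}{3}$, so
$$\int_0^\infty\xi^2d\lambda=\int_0^12\xi\lambda\,d\xi=\frac12 .$$
Since $N\beta^3\kappa q_h^4/4=\mathcal V_N$, we have $\Gamma/\mathcal V_N\to1$ in $L^1$.

By Stein's method [16], the total variation distance between $\mathcal V_N^{-1/2}(\hat F-\mathbb E\hat F)$ and a standard normal variable is at most $2\mathbb E|\Gamma/\mathcal V_N-1|$. Lemma 7.1 transfers the limit to $F$. The variance converges by (7.2). ∎

**Proof of Theorem 2.3.** By Theorem 2.1 we may assume that $y\asymp y_{\min}$. Then (7.2) gives $\operatorname{Var}F\lesssim N^{1/3+16\varepsilon}$.

For the lower bound, Jensen's inequality and (4.1) give
$$\log\mathbb Ee^{y(F-\mathbb EF)}\ge Ny\,\Xi_{\gamma_h}(\theta,y)\gtrsim N^{8\varepsilon}.$$
For a log-concave variable with standard deviation $o(1/y)$, this exponential moment would be bounded. Hence $\operatorname{Var}F\gtrsim y^{-2}\asymp N^{1/3-8\varepsilon}$. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

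### 7.3 Overlap between two replicas

**Proof of Theorem 2.2.** Let $\mathcal K(t,t')$ be the covariance of two copies of $F$ whose couplings have correlation $t$ and whose fields have correlation $t'$. Then
$$\partial_t\mathcal K=\tfrac12N\beta^2\,\mathbb E\langle R^2\rangle,\qquad \partial_{t'}\mathcal K=Nh^2\,\mathbb E\langle R\rangle .$$
By the Hermite expansion, both derivatives are nondecreasing in $t,t'\in[0,1]$.

The normalized squares of $F-\mathbb EF$ and $\hat F-\mathbb E\hat F$ are uniformly integrable, by the proof of Theorem 2.1. So Lemma 7.1 holds in $L^2$. It follows that $\mathcal K$ agrees with the corresponding covariance of $\hat F$ up to $o(\mathcal V_N)$, uniformly in $t$ and $t'$.

The derivatives of the covariance of $\hat F$ are given by Lemma 7.2. Compare difference quotients and use monotonicity. At $t'=1$ we obtain
$$\mathbb E\langle R^2\rangle/q_h^2\to\xi(\lambda)^2,\qquad \liminf\mathbb E\langle R\rangle/q_h\ge\sup_{t'<1}\xi(\lambda,t')=\xi(\lambda).$$
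These two statements imply the theorem. ∎

### 7.4 Uniform field

**Proof of Corollary 2.4.** By gauge symmetry, we may replace $\zeta_i\equiv1$ by independent uniform signs. These match a standard normal variable to three moments. Also $|\partial^l_{\zeta_i}F_N|\lesssim h^l$ for $1\le l\le4$.

Let $e_N$ and $\varsigma$ be the mean and standard deviation for the Gaussian field. Replace the $\zeta_i$ one at a time, as in [6]. For $\varphi$ with bounded derivatives of orders one to four, this changes $\mathbb E\varphi((F_N-e_N)/\varsigma)$ by $O(Nh^4/\varsigma)$. By Theorems 2.1 and 2.3, this tends to zero when $h=o(N^{-3/16})$.

The choice $\varphi(a)=\sqrt{1+a^2}$ bounds the first absolute moment at every stage of the replacement. With that bound, the same estimate applies to $\varphi(a)=a^2$. So the mean, the variance and the limit law all transfer. ∎

## Appendix A Proofs of auxiliary results

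### A.1 Proof of Lemma 3.2

Put $\alpha=u/2$. Let $a_s$ increase from $0$ to $1$ on $(u,u']$, linearly in $p$. Let $Y_s$ be the change in $\Phi_s(Z_s)$ when the source $a_se\cdot x$ is added. Let $\tilde m_s$ be the conditional mean with this source.

Under the planted law, the drift of $Z$ per unit variance is $s\nabla\Phi_s$. Itô's formula gives
$$dY=d\mathcal M-\tfrac s2\,d\langle\mathcal M\rangle+v^{-1}e\cdot\tilde m\,dp ,$$
where $\mathcal M$ is a martingale with $d\langle\mathcal M\rangle\ge N|\tilde m-m|^2dp$. The relative drift of $\exp\big(\alpha(Y_s-v^{-1}\int_u^se\cdot m\,dp)\big)$ is therefore at most
$$\alpha\Big(-\tfrac\alpha2N|\tilde m-m|^2+v^{-1}|e||\tilde m-m|\Big)dp\le\frac{|e|^2}{2Nv^2}\,dp .$$
All later levels exceed $\alpha$, so Jensen's inequality gives $e^{\alpha Y_{u'}}\ge\mathbb E[e^{\alpha e\cdot x}|\mathcal F_{u'}]$. Hence
$$\mathbb E[e^{\alpha e\cdot(x-\bar m)}|\mathcal F_u]\le e^{|e|^2/(2Nv)} .$$
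Replacing $e$ by $e/\alpha$ gives the claim. ∎

### A.2 Proof of Lemma 3.3

Let $\ell(u)^2=\operatorname{Var}L_u=\frac14\operatorname{Var}|m_u|^2+\mathbb E\,m_u^T\mathsf C_um_u$. Put $c^2=a/u_0^2$, so that $\mathbb E\operatorname{tr}\mathsf C_u^2\le c^2$. Then $V\le4\ell^2+c^2$.

For $u<s$ in $I$, write
$$L_s-L_u=X_{u,s}+\tfrac12|m_s-m_u|^2,\qquad X_{u,s}=(x-m_s)\cdot(m_s-m_u).$$
Conditioning on $\mathcal F_s$ gives $\||m_s-m_u|^2\|_2\le\Delta+2\ell(u)+2\ell(s)$. So for any $\delta>0$,
$$\mathbb EX_{u,s}^2\le c\,\big(\Delta+2\ell(u)+2\ell(s)\big)\le\delta\big(\Delta^2+\ell(u)^2+\ell(s)^2\big)+C_\delta c^2 .$$

Let $w=\operatorname{dist}(u,\partial I)/2$. The variable $L_u$ lies above the average of $L_s+X_{s,u}$ over $(u-w,u)$, and below the average of $L_s-X_{u,s}$ over $(u,u+w)$. By (3.1), each of the two averages of $L_s$ has variance $\lesssim a/(u_0w)$. Therefore
$$\ell(u)^2\lesssim\Delta^2+\frac{a}{u_0w}+C_\delta c^2+\delta\,\ell(u)^2+\frac\delta w\int_{u-w}^{u+w}\ell(s)^2ds .$$
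The last averaging operator is bounded on $L^1(I)$. Integrate over $\{w>N^{-10}\}$, use $\ell\lesssim1$ elsewhere, and take $\delta$ small. Since $|I|\le u_0$, the claim follows. ∎

### A.3 Proof of Lemma 4.1

A minimizer exists by compactness in $L^1$. Up to the factor $\theta/4$, the derivative of the functional in $r(u)$ is
$$g=S'(r)q_2-2P'(r)q+(rP)'(r)=S'(r)\big(V+(r-q)^2\big)+2S(r)(r-q).$$
Direct calculation gives
$$\frac{c}{r+y}\le-\frac{S'}{S}\le\frac1{r+y},\qquad |S''|\lesssim\frac{S}{(r+y)^2},\qquad P'=\frac{y}{r+y}\le S\lesssim P'\log N .$$
In particular $g>0$ where $r\ge2$, so the minimizer satisfies $r\le2$.

The variations $r+\epsilon\phi(r)$ with $\phi(0)=0$ show that $g$ has conditional mean zero given $r$, on $\{r>0\}$. Also $g\le0$ on $\{r=0\}$. The variations $r+\epsilon\mathbf 1_{[u_0,1)}$ with $\epsilon>0$ give $\int_{u_0}^1g\ge0$.

Since $p'>0$, the function $q$ is strictly increasing. So $g$ is strictly decreasing on any interval where $r$ is constant. For $u_0$ inside such an interval we would have $\int_{u_0}^1g<0$. Hence $r$ is strictly increasing, and $g=0$ almost everywhere.

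The equation $g=0$ gives $0\le r-q\le V/(r+y)$ and $V\lesssim r(r+y)$. Differentiating it in $u$ gives, almost everywhere,
$$2P'q'+|S'|q_2'=\big((rP)''-2P''q+S''q_2\big)r'\lesssim Sr' .$$
The field component of the minimizing path has a derivative that is positive and at least $\theta P'r'$. Proposition 3.1(2) then gives $\mathbb E\operatorname{tr}\mathsf H^2\lesssim S/(N\theta P'^2)$, which is the stated bound.

Finally, the derivative in $\theta$ at fixed $r$ is $\frac14\int S(r)\big(V+(r-q)^2\big)$, and $(r-q)^2\le V$. ∎

### A.4 Proof of Lemma 4.6

Fix $n\ge4$. We prove by downward induction that $\||m_{y_i}|^2\|_n\le C_2y_i$ for a large fixed $C_2$. This is trivial for $i\ge J-2$. Assume it for $i\ge j$, and put $z=y_j$.

For $i>j$, let $e_i=m_{y_{i+1}}-m_{y_i}$, with $e_J=x-m_{y_J}$. Apply Lemma 3.2 to block $i-1$, and use conditional Jensen. Given $\mathcal F_{y_{i-1}}$, both $e_i$ and $x-m_{y_i}$ are sub-Gaussian with variance parameter $O(M^{-1}y_i^{-2})$. Conditioning on the replica with the smaller index gives
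$$\|e_i\cdot e'_{i'}\|_n\lesssim M^{-1/2}\,\frac{\min(y_i,y_{i'})^{1/2}}{\max(y_i,y_{i'})},\qquad \|(x-m_{y_i})\cdot m'_{y_i}\|_n\lesssim(My_i)^{-1/2}.$$
Summing proves the $L^n$ bound in (1) at $s=y_i$. Conditional Jensen extends it to all $s\ge Lz$.

Next let $u\le z$ and $e=x-m_{Lz}$. Represent $\mathsf H_u$ by an independent replica and apply (1). This gives $\|e^T\mathsf H_ue\|_{n/2}\lesssim M^{-1}\log N$. By Propositions 3.1(2) and 4.5(b), and the Burkholder–Davis–Gundy inequality,
$$\Big\|\int_0^z\operatorname{tr}\mathsf H_u^2\,du\Big\|_n\lesssim\frac{z^5}{\eta K}.$$
Now use
$$(x-m_u)^T\mathsf H_u(x-m_u)\le2e^T\mathsf H_ue+2\|\mathsf H_u\|\,|m_{Lz}-m_u|^2 ,$$
together with Doob's inequality. On any interval $I\subset(0,z)$ of length $\asymp\Delta$, the average of the left side has $L^{n/2}$ norm $\lesssim z^3N^{-3\varepsilon}$. By (3.1),
$$\Big\|\frac1{|I|}\int_I\big(2L_s-q(s)\big)ds\Big\|_n\lesssim zN^{-\varepsilon}. \tag{A.1}$$

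We have $2\mathbb E[L_s|\mathcal F_u]\le|m_u|^2$ for $s\le u$, and the reverse inequality for $s\ge u$. So, up to errors of $L^n$ norm $O(zN^{-\varepsilon})$,
$$q(u-\Delta)\le|m_u|^2\le q(u+\Delta),\qquad \Delta<u\le z/2. \tag{A.2}$$
Since $q(z)\lesssim z$, this proves the induction hypothesis for $j-1$, for large $N$.

As $n$ is arbitrary, (1) follows. By (1), $x\cdot x'-m_{Lz}\cdot m'_{Lz}\prec zK^{-1/2}$. Together with (A.2) at scale $L^2z$, this gives (2).

At a good level, (A.2) gives the first bound in (3). Apply Lemma 3.2 on $(u,u+\Delta/2]$, and then (A.1) on $(u+\Delta/2,u+\Delta)$. This gives
$$\|\mathsf C_u\|\lesssim zN^{-6\varepsilon}+\mathbb E[|m_{u+\Delta/2}|^2|\mathcal F_u]-|m_u|^2\prec zN^{-\varepsilon/2}.$$
The conditional second moment of $m_{Lz}\cdot m'_{Lz}-m_u\cdot m'_u$ is at most
$$2\|\mathsf C_u\|\,\mathbb E[|m'_{Lz}|^2|\mathcal F_u']+2\|\mathsf C_u'\|\,|m_u|^2 .$$
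This proves the second bound in (3). ∎
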